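\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{A L\'evy-Gromov inequality on K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp isoperimetric inequality on compact K\"ahler manifolds with positive Ricci curvature, in which the geodesic balls of complex projective space are the model. The comparison holds for balls up to a certain radius. In all sufficiently high dimensions we find the optimal radius, which tends to half the diameter. As an application, we obtain a sharp Faber-Krahn inequality.
\end{abstract}

\maketitle

\section{Introduction}

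Many sharp estimates on manifolds with positive Ricci curvature descend from one isoperimetric inequality. On a compact connected Riemannian manifold $M$, let $\mu(\Omega)$ and $P(\Omega)$ denote the volume and the perimeter of a set $\Omega$, both divided by $\Vol(M)$.

\begin{theorem}[L\'evy-Gromov \cite{G}]\label{LG}
Let $(M^n,g)$ be a compact Riemannian manifold with $\Ric\geq n-1$. If $\Omega\subset M$, and $\Omega^*\subset\mathbb S^n$ is a geodesic ball with $\mu(\Omega^*)=\mu(\Omega)$, then $P(\Omega)\geq P(\Omega^*)$.
\end{theorem}

By symmetrization, this implies the sharp Sobolev inequalities \cite{I}, the Faber-Krahn inequality \cite{BeM} and the Lichnerowicz estimate. It also contains Bishop's bound for the total volume.

Several of these consequences have been improved on K\"ahler manifolds. Baudoin and Munteanu \cite{BM} improved the Beckner-Sobolev constants and the diameter bound, and their results were refined by Chakraborty, Wang and Wu \cite{CWW}. For the volume, the optimal result is due to Zhang \cite{Z}, after work of Berman-Berndtsson \cite{BB} and Fujita \cite{F}: if $M$ has complex dimension $m$ and $\Ric\geq 2(m+1)$, then
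\begin{equation}\label{zhang}
\Vol(M)\leq \Vol(\CP^m),
\end{equation}
with equality only if $M$ is holomorphically isometric to $\CP^m$. Here $\CP^m$ has holomorphic sectional curvature $4$ and diameter $\frac\pi2$. New proofs were recently given by Datar-Seshadri \cite{DS} and Xiao-Zhou \cite{XZ}.

The purpose of this paper is to find the K\"ahler version of Theorem \ref{LG} itself. Gromov's argument rests on a pointwise comparison of volume elements along geodesics. With $\CP^m$ as the model, pointwise comparison theorems are available under a bisectional curvature bound \cite{LW}, but under a Ricci bound they fail even locally \cite{L}. We are not aware of an earlier isoperimetric comparison with $\CP^m$ that holds for arbitrary sets under a Ricci bound alone.

A ball of radius $r$ in $\CP^m$ has normalized volume $V(r)=\sin^{2m}r$. Its normalized perimeter is $V'(r)=I(V(r))$, where
\[
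I(v)=2m\,v^{1-\frac1{2m}}\sqrt{1-v^{\frac1m}}.
\]
The polynomial
\[
\Phi(x)=(m+1)x^m-2mx+m-1
\]
is convex on $[0,1]$ and, for $m\geq2$, has exactly one root $x_m$ in $(0,1)$. It satisfies $\frac{m-1}{2m}<x_m<\frac12$. Define $r_m$ by $\sin^2r_m=x_m$, so that $r_m\to\frac\pi4$ as $m\to\infty$. Our main result is the following.

\begin{theorem}\label{main}
There are radii $\bar r_m\in(0,r_m]$, with $\bar r_m=r_m$ for all sufficiently large $m$, such that the following holds. Let $(M^m,g)$ be a compact K\"ahler manifold of complex dimension $m\geq2$ with $\Ric\geq2(m+1)$. Then every set $\Omega\subset M$ with $0<\mu(\Omega)\leq V(\bar r_m)$ satisfies
\begin{equation}\label{iso}
P(\Omega)\geq I(\mu(\Omega)).
\end{equation}
Equality holds if and only if $M$ is holomorphically isometric to $\CP^m$ and $\Omega$ is a geodesic ball, up to a null set.
\end{theorem}

In contrast with Theorem \ref{LG}, a restriction on the radius is necessary, and $r_m$ cannot be increased.

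\begin{theorem}\label{sharp}
For every $m\geq2$ and every $v\in(V(r_m),1)$, the blow-up of $\CP^m$ at a point carries a K\"ahler metric with $\Ric\geq2(m+1)$ and a smooth domain $\Omega$ with $\mu(\Omega)=v$ and $P(\Omega)<I(v)$.
\end{theorem}

Thus, in all but finitely many dimensions, the L\'evy-Gromov comparison with balls of $\CP^m$ holds exactly up to the radius $r_m$. In the remaining dimensions we prove it up to a positive radius that does not depend on $M$. We expect that one can take $\bar r_m=r_m$ there as well, but our estimates do not give this. We also leave open the best lower bound for $P(\Omega)$ at larger volumes.

Theorem \ref{main} allows symmetrization onto $\CP^m$.

\begin{theorem}\label{app}
Let $(M^m,g)$ be as in Theorem \ref{main}, let $0<r\leq\bar r_m$, and let $B^*(r)\subset\CP^m$ be a ball of radius $r$.
\begin{enumerate}
\item If $\phi\geq0$ is Lipschitz with $\mu(\{\phi>0\})\leq V(r)$, then its radial nonincreasing rearrangement $\phi^*$ on $\CP^m$ satisfies $\int_M|\nabla\phi|^pd\mu\geq\int_{\CP^m}|\nabla\phi^*|^pd\mu$ for all $p\geq1$.
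\item If $\Omega$ is a domain with $\mu(\Omega)=V(r)$, then the first Dirichlet eigenvalues satisfy $\lambda_1(\Omega)\geq\lambda_1(B^*(r))$.
\item Every geodesic ball satisfies $\Vol(B(o,r))\geq\Vol(M)\sin^{2m}r$.
\end{enumerate}
\end{theorem}

The bound (\ref{zhang}) is the limit of (3) as $r\to0$. We use Zhang's theorem only for the equality case of Theorem \ref{main}.

Let us describe the proof and its sources. On a K\"ahler manifold the Bochner formula splits into two identities, which was exploited in \cite{Mu}, and in \cite{BM} they are added with a constant relative weight. Xiao and Zhou \cite{XZ} apply them to the logarithm of a Green's function, with weights that depend on its gradient and cancel the terms linear in the Hessian. Outside an isoperimetric region we use a variant of their construction, based on a different equation. Inside, we use a K\"ahler analogue of Reilly's argument \cite{R}. An equation whose right side depends on the gradient and on a distance function is also used in \cite{HKKZ}.

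The new difficulty is that the two sides require different weights. A jump of the weight would produce a boundary term involving the Levi form, which constant mean curvature does not control. We therefore solve one equation across the boundary and interpolate between the weights in a layer. The interpolation is arranged so that its error is quadratic in the deviation from the model. This error is then absorbed by a Hardy inequality along normal geodesics.

Section \ref{Ineq} contains the integral inequality, and the weights are constructed in Section \ref{Weights}. We prove Theorem \ref{main} in Section \ref{Iso}, and Theorems \ref{sharp} and \ref{app} in Section \ref{Ex}.

\section{An integral inequality for K\"ahler manifolds}\label{Ineq}

Throughout, $(M^m,g,J)$ is a compact connected K\"ahler manifold with $m\geq2$ and $\Ric\geq2(m+1)$. Volume and surface integrals are divided by $\Vol(M)$.

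A symmetric endomorphism $A$ is the orthogonal sum of $A^\pm=\frac12(A\mp JAJ)$. Here $A^+$ commutes with $J$, and $A^-$ anticommutes with $J$ and is trace free. For a unit vector $\nu$ write $A_{\nu\nu}=\langle A\nu,\nu\rangle$. Since $|A^\pm J\nu|=|A^\pm\nu|$, we have
\begin{equation}\label{z1}
|A^\pm|^2\geq2|A^\pm\nu|^2,\qquad \langle A\nu,A^+\nu\rangle\geq-\tfrac14|A^-\nu|^2\geq-\tfrac18|A^-|^2 .
\end{equation}
If $A$ is trace free, the Cauchy-Schwarz inequality on $\{\nu,J\nu\}^\perp$ gives
\begin{equation}\label{z2}
|A^+|^2\geq\tfrac{2m}{m-1}(A^+_{\nu\nu})^2 .
\end{equation}
For a function $u$ we set
\[
X=\nabla u,\qquad t=|X|,\qquad \nu=X/t,\qquad S=\nabla^2u .
\]

\begin{proposition}\label{Bochner}
Let $u\in W^{2,p}(M)$ and $B\in W^{1,p}(M)$ for all $p<\infty$. Then $\int_M\mathcal B\leq0$, where
\[
\mathcal B=|S^-|^2+B|S^+|^2-\tfrac{1+B}2(\Delta u)^2+2(m+1)t^2+\big\langle\nabla B,S^+X-\tfrac12(\Delta u)X\big\rangle .
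\]
\end{proposition}

\begin{proof}
By approximation we may assume that $u$ and $B$ are smooth. The form $\sqrt{-1}\partial\bar\partial u$ is closed, so $\dv S^+=\frac12d\Delta u$. The Ricci identity then gives $\dv S^-=\frac12d\Delta u+\Ric(X,\cdot)$. Hence $W^\pm=\frac12(\Delta u)X-S^\pm X$ satisfy
\[
\dv W^+=\tfrac12(\Delta u)^2-|S^+|^2,\qquad \dv W^-=\tfrac12(\Delta u)^2-|S^-|^2-\Ric(X,X).
\]
Therefore $\mathcal B\leq-\dv(W^-+BW^+)$, with equality on $\CP^m$.
\end{proof}

Given one more function $f$, we will estimate
\[
\mathcal E=\mathcal B+\dv(fX)
\]
from below. At a point where $t>0$, let $a,h,w$ be numbers with $a+h+2(m-1)w=\Delta u$. Let $S_0$ have the eigenvalue $a$ on $\nu$, $h$ on $J\nu$, and $w$ on $\{\nu,J\nu\}^\perp$. Put
\[
T=S-S_0,\qquad Q=|T^-|^2+B|T^+|^2 .
\]
Then $T$ is trace free and $\nabla t=a\nu+T\nu$. Expanding the squares, we get
\begin{equation}\label{z3}
\begin{split}
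\mathcal E={}&\Lambda+Q+2(a-h)T^-_{\nu\nu}+2B(a+h-2w)T^+_{\nu\nu}\\
&+\langle\nabla B,T^+X\rangle+\langle\nabla f-(m-1)w\nabla B,X\rangle,
\end{split}
\end{equation}
where
\[
\Lambda=|S_0^-|^2+B|S_0^+|^2-\tfrac{1+B}2(\Delta u)^2+2(m+1)t^2+f\Delta u .
\]
In particular, if
\begin{equation}\label{z4}
df-(m-1)w\,dB=-2(a-h)\frac{dt}t,
\end{equation}
then
\begin{equation}\label{z5}
\mathcal E=\lambda+Q+\langle\nabla B-R\nu,T^+X\rangle,
\end{equation}
where
\begin{equation}\label{z6}
\lambda=\Lambda-2a(a-h),\qquad tR=2(a-h)-2B(a+h-2w).
\end{equation}

\section{Weights modeled on complex projective space}\label{Weights}

Let $\delta>0$ be a small absolute constant, which will be decreased finitely many times. The letters $c,C$ denote positive constants independent of $m$, $\delta$ and all other data. Set
\[
\bar x=\min\{0.501,\ \delta m\}.
\]
In this section we fix a radius $r\in(0,\frac\pi2)$ with $\sin^2r\leq\bar x$, and write
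\[
\tau=\sin r,\qquad x=\tau^2,\qquad \kappa=\frac{x^m}{1-x^m}.
\]
Note that $\tan^2r\leq3\delta m$. Primes on functions of $t$ denote $d/dt$.

We begin with the weights to be used outside the region. The relation
\[
t^2=\kappa\,\frac{1-y^m}{y^{m-1}},\qquad y=\sin^2\varrho=e^{-2\theta},
\]
is a decreasing diffeomorphism between $\varrho\in(0,\frac\pi2]$ and $t\in[0,\infty)$, under which $\varrho=r$ corresponds to $t=\tau$. Define the following smooth functions of $t$:
\begin{gather*}
a_e=\frac{dt}{d\varrho},\qquad w_e=t\cot\varrho,\qquad h_e=2t\cot2\varrho=w_e-\frac{t^2}{w_e},\qquad
b=\frac{m\coth m\theta-\coth\theta}{m-1},\\
f_e=2a_e+2(m-1)(1+b)w_e,\qquad D_e=a_e+h_e+2(m-1)w_e .
\end{gather*}
Since $t^2=2\kappa e^{(m-2)\theta}\sinh m\theta$, we have
\begin{equation}\label{e1}
-\frac{a_e}{w_e}=\frac{d\log t}{d\theta}=\frac{m-2+m\coth m\theta}2\geq\max\Big\{m-1,\frac1{2\theta}\Big\}.
\end{equation}
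As a function of $\varrho$, the quotient $D_e/\sqrt\kappa$ is independent of $r$, continuous on $(0,\frac\pi2]$ and positive near $0$. Hence
\begin{equation}\label{e2}
D_e\geq-C_m\sqrt\kappa,\qquad D_e(0)=-2\sqrt{m\kappa}<0,
\end{equation}
with $C_m$ depending only on $m$.

\begin{lemma}\label{ext}
The functions $(a,h,w,B,f)=(a_e,h_e,w_e,b,f_e)$ satisfy (\ref{z4}), and the quantities in (\ref{z6}) are $R=a_eb'$ and $\lambda=2m\kappa$. Moreover, $b(\tau)\geq0.99$ and
\begin{equation}\label{e3}
0\leq b\leq1,\qquad 0\leq tb'\leq2b,\qquad 1-b+tb'\leq C\min\{1,\ x+x^2/t^2\}.
\end{equation}
\end{lemma}

\begin{proof}
Put $U=m\coth m\theta$ and $K=\coth\theta=1+2\tan^2\varrho$. By (\ref{e1}) and $(m-1)b=U-K$,
\[
R\tan\varrho=-(m+1+U-K)+b(m-1+U+K)=\frac{U^2-K^2}{m-1}-(m+1)=-\frac{db}{d\theta}.
\]
Thus $R=db/d\varrho=a_eb'$. When this is substituted in (\ref{z4}), the terms containing $b$ cancel, and (\ref{z4}) becomes
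\[
\Big(\frac{d^2}{d\varrho^2}+\big((2m-3)\cot\varrho+\tan\varrho\big)\frac d{d\varrho}-4(m-1)\cot^2\varrho\Big)t^2=0 .
\]
This holds because the operator annihilates $\sin^2\varrho$ and $\sin^{2-2m}\varrho$.

To find $\lambda$, apply (\ref{z5}) on $\CP^m$ to the radial function $u$ with $du/d\varrho=t$. Then $T=0$, so $\lambda$ is the divergence of
\[
f_eX-W^--bW^+=\big(2a_e-h_e+(m-1)(1+b)w_e\big)X=-\frac{w_eX}{\cos^2\varrho}=-2m\kappa\,\frac{1-V(\varrho)}{V'(\varrho)}\,\partial_\varrho .
\]
This divergence equals $2m\kappa$.

As a function of $\theta$, $b$ has the limits $0$ at $0$ and $1$ at $\infty$, and it is increasing because $\sinh m\theta\geq m\sinh\theta$. It is concave because $\theta^3\cosh\theta/\sinh^3\theta$ is decreasing. Indeed, the latter amounts to $2\theta(2+\cosh2\theta)\geq3\sinh2\theta$, which holds term by term in the power series. Hence $\theta\,db/d\theta\leq b$, and (\ref{e1}) gives $0\leq tb'\leq2b$. Next,
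\[
1-b\leq\frac{K-1}{m-1}=\frac{2\tan^2\varrho}{m-1},\qquad tb'\leq\frac{db}{d\theta}\leq\frac1{\sinh^2\theta}=\frac{4y}{(1-y)^2}.
\]
So $b(\tau)\geq1-12\delta$ and, as $1-b+tb'\leq2$, also $1-b+tb'\leq Cy$. If $t\geq\tau$ then $y\leq x$. If $t\leq\tau$ then $y^{m-1}\leq x^{m-1}\cdot2x/t^2$, so $y\leq2x^2/t^2$. This proves (\ref{e3}).
\end{proof}

We turn to the weights to be used inside the region. Let
\[
L=x+(1-x)\big(m+(m-1)b(\tau)\big)=\frac{2m(1-x)}{1-x^m}-1=m+\frac{\Phi(x)}{1-x^m},
\]
and let $\varepsilon=(1-L/m)_+$. Thus $\varepsilon=0$ exactly when $r\leq r_m$. If $\varepsilon>0$, then $x>\frac14$, so $m>\frac1{4\delta}$ and $L/m\geq0.998-\frac1m$. We may therefore assume $\varepsilon\leq\min\{x,0.003\}$.

Set $t_1=1.01\tau$. For $0\leq t\leq t_1$ and $0\leq B\leq1.1$, define functions of $(t,B)$ by
\begin{gather*}
a_i=w_i=\sqrt{\frac{L-t^2}{m+(m-1)B}},\qquad h_i=w_i-\frac{t^2}{w_i},\\
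f_i=2\big(m+(m-1)B\big)w_i,\qquad D_i=a_i+h_i+2(m-1)w_i .
\end{gather*}
From $b(\tau)\geq0.99$ and $t_1^2-x\leq0.0101$ we get
\begin{equation}\label{i1}
0.46\leq w_i^2\leq2,\qquad 0.9\leq D_i\leq3m .
\end{equation}
Define $\beta(t)$ by the condition $w_i(t,\beta(t))^2=1-\varepsilon-t^2$, that is,
\[
\beta(t)=\frac{\beta_0+t^2}{1-\varepsilon-t^2},\qquad\beta_0=\frac{(L-m)_+}{m-1}.
\]
The role of $\varepsilon$ is to keep $\beta$ nonnegative. We have
\begin{equation}\label{i2}
\beta'=\frac{2t(1+\beta)}{1-\varepsilon-t^2},\qquad 0\leq\beta(\tau)-b(\tau)=\frac{(m+(m-1)b(\tau))\,\varepsilon}{(m-1)(1-x-\varepsilon)}\leq7\varepsilon .
\end{equation}
As $(1+\beta)(1-\varepsilon-t^2)$ is constant, it follows that on $[0,t_1]$
\begin{equation}\label{i3}
c\min\{1,t^2/x\}\leq\beta\leq1.1,\qquad 0\leq t\beta'\leq\min\{5,C\beta\},\qquad|\beta-1|\leq Cx .
\end{equation}

\begin{lemma}\label{int}
With $t$ and $B$ as independent variables, $(a_i,h_i,w_i,f_i)$ satisfy (\ref{z4}), and the quantities in (\ref{z6}) are $R=2(1+B)t/w_i$ and $\lambda=2mL$. In particular, $R=w_i\beta'(t)$ when $B=\beta(t)$.
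\end{lemma}

\begin{proof}
Let $N=m+(m-1)B$, so that $f_i=2\sqrt{N(L-t^2)}$. Then $\partial_Bf_i=(m-1)w_i$ and $\partial_tf_i=-2t/w_i$, which is (\ref{z4}). The formula for $R$ is immediate. Finally,
\begin{gather*}
|S_0^-|^2-\tfrac12D_i^2=-2m^2w_i^2+2mt^2,\qquad f_iD_i=4mNw_i^2-2Nt^2,\\
|S_0^+|^2-\tfrac12D_i^2=-2m(m-1)w_i^2+2(m-1)t^2,
\end{gather*}
and $2a_i(a_i-h_i)=2t^2$. Hence $\lambda=2m(Nw_i^2+t^2)=2mL$.
\end{proof}

For $t>t_1$ we let $a_i,h_i,w_i,f_i,D_i$ and $\beta$ keep the values they have at $t=t_1$. The jump between the two sides is measured by
\[
\Psi(t)=t\big(f_i(t,b(t))-f_e(t)\big).
\]
At $t=\tau$ and $B=b(\tau)$ we have $w_i=w_e=\cos r$. So (\ref{e1}) gives
\[
\Pi:=\Psi(\tau)=\frac{2m\sin r\cos r}{1-x^m},\qquad m\tau\leq\Pi\leq2m .
\]
Let $H(r)=(2m-1)\cot r-\tan r=I'(V(r))$. Since $H$ is decreasing, $I$ is strictly concave. One checks directly that $2m(L-\kappa)=\Pi H(r)$ and $2m(L+1)x^m=\Pi I(x^m)$. Therefore
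\begin{equation}\label{tangent}
2mLv+2m\kappa(1-v)=\Pi\,\ell_r(v),
\end{equation}
where $\ell_r$ is the tangent line of $I$ at $V(r)$.

\begin{lemma}\label{jump}
The function $\Psi$ increases from $0$ to $\Pi$ on $[0,\tau]$ and strictly decreases afterwards, and
\begin{equation}\label{j1}
\Psi(t)\leq\Pi-\tfrac m2(t-\tau)^2\cot r .
\end{equation}
Its positive zero $t_2$ satisfies $t_1<t_2<4\tau$.
\end{lemma}

\begin{proof}
For $t<t_1$, both sides satisfy $f=2a+2(m-1)(1+b)w$ and (\ref{z4}). Hence
\[
\Psi'=2(h_i-h_e)+(m-1)(2+2b+tb')(w_i-w_e).
\]
For $t>t_1$ the same formula holds with $w_i$ in place of $h_i$. Now $w_i(t,b(t))$ is nonincreasing and $w_e/t$ is increasing. So $w_e-w_i$ has the sign of $t-\tau$, and $|w_e-w_i|\geq|t-\tau|\cot r$. Since $h=w-t^2/w$ on both sides, we get
\[
(t-\tau)\Psi'\leq-2m(t-\tau)^2\cot r\qquad\text{for }t<t_1 .
\]
For $t>t_1$ we have $t\leq101(t-\tau)$, so for small $\delta$
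\[
\Psi'\leq-2m(t-\tau)\cot r+2t\tan r\leq-m(t-\tau)\cot r .
\]
This proves the monotonicity and (\ref{j1}), which gives $(t_2-\tau)^2\leq4x/(1-x^m)<9x$.

At $t=t_1$ we have $y\leq x$, so $\cot^2\varrho\leq t^2y^{m-2}/\kappa\leq t^2/x^2$ and $w_e\leq1.03<2w_i$. By (\ref{e1}), $f_e\leq2(m-1)bw_e$, while $f_i\geq4(m-1)bw_i$. Thus $\Psi(t_1)>0$.
\end{proof}

From now on we let $a_e,h_e,w_e,f_e,D_e$ and $b$ keep, for $t>t_2$, the values they have at $t_2$. The bounds (\ref{e2}) and (\ref{e3}) remain true, and $\Psi=0$ for $t\geq t_2$. In particular $0\leq\Psi\leq\Pi$ everywhere.

It remains to pass from $b$ to $\beta$. The variable $s\geq0$ will be the depth inside the region. For $s\geq r/2$ put $B(s,t)=\beta(t)$. For $s\leq r/2$ put
\begin{gather*}
\chi=\cos^2\frac{\pi s}r,\qquad z=\sin(r-s),\qquad k=\cos(r-s),\qquad\hat t=t+\tau-z,\\
\gamma=\beta(z)\frac{b(\hat t)}{\beta(\tau)},\qquad B(s,t)=(1-\chi)\beta(t)+\chi\gamma .
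\end{gather*}
Then $B(0,t)=b(t)$. If $\varepsilon=0$, then also $B(s,z)=\beta(z)$, so the interpolation changes nothing on the model, where $t=z$. The partial derivatives are
\begin{equation}\label{b1}
B_t=(1-\chi)\beta'(t)+\chi\gamma_t,\qquad
B_s=\chi_s(\gamma-\beta(t))+\chi k\gamma_t-\chi k\beta'(z)\frac{b(\hat t)}{\beta(\tau)} .
\end{equation}

\begin{lemma}\label{interp}
We have $c\min\{1,t^2/x\}\leq B\leq1.1$ and $0\leq tB_t\leq\min\{5,CB\}$, and $tB_t\leq2$ for $t>t_1$. Let $\omega(s)=x/(x+s)^2$. For $s<r/2$ we have $\omega\geq c$ and
\begin{align}
t^2(B_t^2+B_s^2)&\leq Cx\omega B&&\text{if }t\leq4\tau,\label{b2}\\
B_t=0,\qquad B_s^2&\leq CxB&&\text{if }t>4\tau.\label{b3}
\end{align}
\end{lemma}

\begin{proof}
The inequality $0\leq tb'\leq2b$ gives $b(t)\geq b(\tau)\min\{1,t^2/x\}$. As $\hat t\geq t$ and $\frac\tau2\leq z\leq\tau$, the first assertions follow from (\ref{e3}) and (\ref{i3}). Also $\omega\geq c$, because $x+s\leq C\tau$.

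Let $t\leq4\tau$. Then $t^2\leq CxB$, so the terms of (\ref{b1}) containing $\beta'$, which are bounded, obey (\ref{b2}). Since $\hat t\geq s\cos r\geq s/2$, (\ref{e3}) gives
\[
\frac{t^2\chi^2\gamma_t^2}B\leq\frac{\hat t^2b'(\hat t)^2}{b(\hat t)}\leq2\hat t\,b'(\hat t)\leq C\min\Big\{1,x+\frac{x^2}{s^2}\Big\}\leq Cx\omega .
\]
For the last term we use $\chi_s^2\leq C\chi(1-\chi)/x$ and $\chi(1-\chi)|\gamma-\beta|\leq B$. By (\ref{e3}) and (\ref{i3}), $|\gamma-\beta|\leq C(x+x^2/t^2)$, so
\[
\frac{t^2\chi_s^2(\gamma-\beta)^2}B\leq C\frac{t^2}x|\gamma-\beta|\leq Cx .
\]
This proves (\ref{b2}). If $t>4\tau$, then $\beta'(t)=\gamma_t=0$, $|\gamma-\beta|\leq Cx$, $\beta'(z)\leq C\tau$ and $B\geq c$. This proves (\ref{b3}).
\end{proof}

\section{The isoperimetric inequality}\label{Iso}

Fix $0<v\leq V(r_m)$, and let $\Omega$ minimize the perimeter among sets with $\mu(\Omega)=v$. We recall the standard facts that we need.

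Such a minimizer exists and may be taken open. Its boundary $\Sigma$ is a smooth hypersurface of constant mean curvature outside a closed nowhere dense subset of dimension at most $2m-8$, see \cite{Mo}. A point of $\Sigma$ nearest to a point of $\Omega$ is regular \cite{G}. Since $\Ric\geq0$, the isoperimetric profile of $M$ is concave, and the mean curvature of $\Sigma$ for the outward normal $n$ lies between its one-sided derivatives at $v$, see \cite{BP,Ba}. The profile is symmetric about $\frac12$ and $v<\frac12$, so this mean curvature is nonnegative.

Let $s=d(\cdot,M\setminus\Omega)$. We consider the equation
\begin{equation}\label{pde}
\Delta u=\begin{cases}\sigma D_i\big(t,B(s,t)\big)&\text{in }\Omega,\\ D_e(t)&\text{in }M\setminus\Omega,\end{cases}
\qquad t=|\nabla u| .
\end{equation}
The parameter $x=\sin^2r$ of Section \ref{Weights} is one of the unknowns, and need not equal $v^{1/m}$.

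\begin{lemma}\label{exist}
There are $x\in(0,\bar x]$ and $\sigma\in[0,1]$, with $\sigma=1$ or $x=\bar x$, for which (\ref{pde}) has a solution $u$ that lies in $W^{2,p}(M)$ for all $p<\infty$.
\end{lemma}

\begin{proof}
For $\eta\in[\eta_0,\bar x+1]$ put $x=\min\{\eta,\bar x\}$ and $\sigma=1-(\eta-\bar x)_+$. Let $G(\eta,u)$ be the right side of (\ref{pde}) and let $\bar G$ be its mean value. By (\ref{e2}) and (\ref{i1}) we can fix $\eta_0\in(0,\bar x)$ so small that $\bar G(\eta_0,u)\geq0.9v-C_m\sqrt\kappa>0$ for all $u$.

The map $G:[\eta_0,\bar x+1]\times C^1(M)\to L^\infty(M)$ is bounded and continuous. Let $\mathrm{pr}$ be the nearest point projection of $\mathbb R$ onto $[\eta_0,\bar x+1]$. By the $L^p$ estimates and Schauder's theorem, the map
\[
(\eta,u)\mapsto\big(\mathrm{pr}(\eta+\bar G),\ \Delta^{-1}(G-\bar G)\big)
\]
has a fixed point. If $\bar G<0$ there, then $\eta=\eta_0$, which we have excluded. If $\bar G>0$, then $\eta=\bar x+1$ and $\sigma=0$. Since $D_e(0)<0$, we get $\Delta u\leq-\bar G<0$ near a minimum point of $u$, which contradicts the maximum principle. Hence $\bar G=0$.
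\end{proof}

Fix this solution. The function $B=B(s,t)$ lies in $W^{1,p}(M)$ and equals $b(t)$ outside $\Omega$. Away from $\Sigma$ the right side of (\ref{pde}) is in $W^{1,p}$, so $u$ is $C^2$ there. Define $\mathcal E$ using $f=f_i(t,B)$ in $\Omega$ and $f=f_e(t)$ in $M\setminus\overline\Omega$. Both $f_i(t,B)X$ and $f_e(t)X$ are continuous $W^{1,p}$ fields on $M$. So Proposition \ref{Bochner} and the divergence theorem yield
\begin{equation}\label{a1}
\int_M\mathcal E\leq\int_\Sigma\Psi(t)\langle\nu,n\rangle .
\end{equation}

The pointwise statements below hold almost everywhere. The corners of our Lipschitz functions cause no difficulty in the chain rule, because the gradient of a Sobolev function vanishes almost everywhere on each level set. For the same reason $S=0$ and $\mathcal E=0$ almost everywhere on $\{t=0\}$. By (\ref{pde}), this set is null outside $\Omega$, and it is null in $\Omega$ if $\sigma>0$.

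\begin{lemma}\label{out}
In $M\setminus\overline\Omega$ we have $\mathcal E\geq2m\kappa$.
\end{lemma}

\begin{proof}
We drop the subscript $e$. If $t\leq t_2$, then (\ref{z5}), Lemma \ref{ext} and (\ref{z1}) give
\[
\mathcal E=2m\kappa+Q+tb'\langle T\nu,T^+\nu\rangle\geq2m\kappa .
\]
If $t>t_2$, then $B$ and $f$ are locally constant and $\Lambda\geq2m\kappa+2a(a-h)$. Completing the squares in (\ref{z3}) by means of (\ref{z1}) and (\ref{z2}), we get
\[
\mathcal E-2m\kappa\geq2a(a-h)-\tfrac12(a-h)^2-\tfrac{m-1}{2m}(a+h-2w)^2 .
\]
Let $Z=w-a$. By (\ref{e1}), $Z\geq mw$. Hence $-a\geq\frac{m-1}mZ$ and $0\leq w-h=w\tan^2\varrho\leq3\delta Z$. The right side is therefore at least
\[
\Big(\frac{3(m-1)}{2m}-\frac12-C\delta\Big)Z^2\geq\Big(\frac14-C\delta\Big)Z^2\geq0 .\qedhere
\]
\end{proof}

Let $\Omega'=\Omega\cap\{s<r/2\}$. Put $e=-\nabla s$ in $\Omega$ and $e=n$ on $\Sigma$. On $\Omega'\cup\Sigma$ we measure the deviation from the model by
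\[
\varphi=\min\{|X-ze|,\ \tau/100\}.
\]
In the next two lemmas, $T$ and $Q$ are formed with $a_i,h_i,w_i$.

\begin{lemma}\label{in}
If $\sigma=1$, then in $\Omega$
\[
\mathcal E\geq2mL+\tfrac1{24}Q-C(\omega\varphi^2+\varepsilon^2)\mathbf 1_{\Omega'} .
\]
Moreover, at points of $\Omega'$ where $\varphi<\tau/100$,
\begin{equation}\label{a2}
|Se-ke|^2\leq C(Q+\varphi^2+\varepsilon^2).
\end{equation}
\end{lemma}

\begin{proof}
We drop the subscript $i$. We have $\nabla B=B_t(w\nu+T\nu)-B_se$. Let
\[
Y=B_tw\nu-B_se-R\nu\,\mathbf 1_{\{t\leq t_1\}} .
\]
If $t\leq t_1$, then (\ref{z5}) and Lemma \ref{int} give
\[
\mathcal E=2mL+Q+tB_t\langle T\nu,T^+\nu\rangle+\langle Y,T^+X\rangle .
\]
If $t>t_1$, then $\nabla f=(m-1)w\nabla B$. So (\ref{z3}) gives the same expression plus
\[
2t_1^2+2(m+1)(t^2-t_1^2)+\frac{2t_1^2}w\big(T^-_{\nu\nu}-BT^+_{\nu\nu}\big).
\]
By (\ref{z1}) and (\ref{i1}), the absolute value of the last term is at most
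\[
\tfrac23Q+\tfrac34(1+B)t_1^4/w^2\leq\tfrac23Q+2t_1^2 .
\]
Recall that $tB_t\leq5$ in the first case and $tB_t\leq2$ in the second. By (\ref{z1}), at least $\frac1{12}Q$ is left in both cases. We use half of it on the term containing $Y$, and obtain
\begin{equation}\label{a3}
\mathcal E\geq2mL+\tfrac1{24}Q+2(m+1)(t^2-t_1^2)_+-\frac{6t^2|Y|^2}B .
\end{equation}
In $\Omega\setminus\Omega'$ we have $Y=0$ by Lemma \ref{int}. In $\Omega'$ there are three cases.

If $t>4\tau$, then (\ref{b3}) gives $t^2|Y|^2/B\leq Cxt^2\leq C\delta mt^2$. For small $\delta$ this is absorbed by the third term of (\ref{a3}).

If $t\leq4\tau$ and $\varphi=\tau/100$, then (\ref{b2}), $t^2\leq CxB$ and $R\leq C$ give $t^2|Y|^2/B\leq Cx\omega\leq C\omega\varphi^2$.

Finally, suppose $\varphi<\tau/100$. Then
\[
|t-z|=|\hat t-\tau|\leq\varphi,\qquad t|\nu-e|\leq2\varphi,\qquad 0.49\tau\leq t<t_1,\qquad B\geq c .
\]
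By (\ref{e3}), $b'\leq C$ on $[\frac\tau2,\infty)$. Together with (\ref{i2}), this shows that $b(\hat t)/\beta(\tau)-1$, $\gamma-\beta(t)$ and $B-\beta(t)$ are $O(\varphi+\varepsilon)$, with absolute constants. Since $|\partial_Bw|\leq C$ and $w(t,\beta(t))^2=1-\varepsilon-t^2$, we also have $w-k=O(\varphi+\varepsilon)$. Hence each of
\[
R,\qquad w\beta'(t),\qquad k\beta'(z)b(\hat t)/\beta(\tau)
\]
equals $2(1+\beta(z))z/k+O(\varphi+\varepsilon)$. By (\ref{b1}),
\begin{align*}
Y={}&(1-\chi)\big(w\beta'(t)-R\big)\nu+\chi\Big(k\beta'(z)\frac{b(\hat t)}{\beta(\tau)}e-R\nu\Big)\\
&+\chi\gamma_t(w\nu-ke)-\chi_s(\gamma-\beta(t))e .
\end{align*}
As $t|\chi_s|\leq C$, we conclude that $t|Y|\leq C(\varphi+\varepsilon)$. This proves the first assertion, because $\omega\geq c$.

In the same case $S_0e=we-\langle JX,e\rangle JX/w$, and $|\langle JX,e\rangle|=|\langle J(X-ze),e\rangle|\leq\varphi$. Since $|T|^2\leq CQ$, this proves (\ref{a2}).
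\end{proof}

The next lemma is the only place where we use that $\Omega$ is a minimizer, apart from the regularity of $\Sigma$.

\begin{lemma}\label{Hardy}
If $\sigma=1$, then
\[
\int_{\Omega'}\omega\varphi^2\leq C\int_\Sigma\varphi^2+C\delta^{1/6}\int_\Omega Q+C\varepsilon^2v .
\]
\end{lemma}

\begin{proof}
Up to a null set, $\Omega'$ is the disjoint union of the inward normal geodesics from the regular points of $\Sigma$, each followed up to its cut point or to $s=r/2$. On one such geodesic let $j(s)$ be the Jacobian of the normal exponential map. The Riccati equation and the sign of the mean curvature give
\[
j(0)=1,\qquad j_s\leq-ms\,j .
\]
Along the geodesic $e$ is parallel, and the derivative of $X-ze$ is $ke-Se$. So (\ref{a2}) gives
\begin{equation}\label{h1}
\varphi_s^2\leq C(Q+\omega\varphi^2+\varepsilon^2).
\end{equation}
We claim that
\begin{equation}\label{h2}
\int\omega\varphi^2j\,ds\leq4\varphi(0)^2+16\delta^{1/6}\int\varphi_s^2j\,ds .
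\end{equation}

Suppose first that $x\leq m^{-1/2}$. Then $x^3\leq x/m\leq\delta$, so $r\leq2\delta^{1/6}$. As $j$ is nonincreasing, $\varphi(s)^2j(s)\leq2\varphi(0)^2+r\int\varphi_s^2j\,ds$. Now (\ref{h2}) follows from $\int_0^\infty\omega\,ds=1$.

Suppose next that $x>m^{-1/2}$. Then $\omega\leq\sqrt m$ and $m^{-3/2}\leq\delta$. The function $q=2-\min\{1,\sqrt m\,s\}$ satisfies $-(qj)_s\geq\sqrt m\,j$. Integrating by parts, we get
\[
\sqrt m\int\varphi^2j\,ds\leq2\varphi(0)^2+4\int|\varphi\varphi_s|j\,ds .
\]
Hence $\sqrt m\int\varphi^2j\,ds\leq4\varphi(0)^2+16m^{-1/2}\int\varphi_s^2j\,ds$, which again implies (\ref{h2}).

Insert (\ref{h1}) in (\ref{h2}), absorb the term containing $\omega\varphi^2$, and integrate over $\Sigma$.
\end{proof}

When $\sigma<1$, a rough bound will be enough.

\begin{lemma}\label{crude}
For any $\sigma\in[0,1]$ we have $\mathcal E\geq-Cm^2$ in $\Omega$.
\end{lemma}

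\begin{proof}
Let $Q_0=|S^-|^2+B|S^+|^2$. We insert $\nabla t=S\nu$ and $\nabla B=B_tS\nu-B_se$ in the definition of $\mathcal E$. Apart from those containing $\Delta u$, the terms quadratic in $S$ add up to $Q_0+tB_t\langle S\nu,S^+\nu\rangle\geq\frac38Q_0$. For the other terms, (\ref{i1}) and Lemma \ref{interp} give
\[
|\Delta u|+f_i+|\partial_Bf_i|\leq Cm,\qquad t|\partial_tf_i|+tB_t\leq CB,\qquad t|B_s|\leq C(1+\tau t)\sqrt B .
\]
Since $B|S|\leq C\sqrt{Q_0}$, it follows that
\begin{align*}
\mathcal E&\geq\tfrac38Q_0+2(m+1)t^2-C(m+\tau t)\big(\sqrt{Q_0}+m\big)\\
&\geq2(m+1)t^2-Cxt^2-Cm^2 .
\end{align*}
As $x\leq\delta m$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It is enough to treat the minimizer $\Omega$. Suppose first that $\sigma<1$, so that $x=\bar x$. By (\ref{a1}), Lemmas \ref{out} and \ref{crude}, and $\Psi\leq\Pi\leq2m$,
\[
P(\Omega)\geq\kappa(1-v)-Cmv .
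\]
If $v\leq\bar x^m$, the right side is at least $\bar x^m-Cmv$. As $I(v)\leq2mv^{1-\frac1{2m}}$, there is an absolute constant $C_0\geq1$ such that $P(\Omega)>I(v)$ whenever
\begin{equation}\label{m1}
C_0\,m\,v^{1-\frac1{2m}}\leq\bar x^m .
\end{equation}
We define $\bar r_m$ to be the largest radius in $(0,r_m]$ for which $v=V(\bar r_m)$ satisfies (\ref{m1}), and we assume $v\leq V(\bar r_m)$. For large $m$ we have $\bar x=0.501$, while $V(r_m)<2^{-m}$. Hence $\bar r_m=r_m$ for all sufficiently large $m$.

Now suppose that $\sigma=1$. We claim that on $\Sigma$
\begin{equation}\label{m2}
\Pi-\Psi(t)\langle\nu,n\rangle\geq c\,\frac m\tau\,\varphi^2\geq c\,\delta^{-1/2}\varphi^2 .
\end{equation}
If $\Psi(t)\langle\nu,n\rangle\leq0$, this follows from $\Pi\geq m\tau$. Otherwise $t<t_2<4\tau$, and the left side is at least $\max\{\Pi-\Psi(t),\ \Pi(1-\langle\nu,n\rangle)\}$. Then (\ref{m2}) follows from (\ref{j1}) and
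\[
\varphi^2\leq|X-\tau n|^2\leq(t-\tau)^2+8\tau^2(1-\langle\nu,n\rangle).
\]
Combining (\ref{a1}), (\ref{m2}), Lemmas \ref{out} and \ref{in}, and (\ref{tangent}), we get
\[
\Pi\big(P(\Omega)-\ell_r(v)\big)\geq\frac1{24}\int_\Omega Q+c\,\delta^{-1/2}\int_\Sigma\varphi^2-C\int_{\Omega'}\omega\varphi^2-C\varepsilon^2v .
\]
For small $\delta$, Lemma \ref{Hardy} turns this into
\begin{equation}\label{m3}
\Pi\big(P(\Omega)-\ell_r(v)\big)\geq\frac1{48}\int_\Omega Q+\int_\Sigma\varphi^2+\int_{\Omega'}\omega\varphi^2-C\varepsilon^2v .
\end{equation}
If $r\leq r_m$, then $\varepsilon=0$, and $P(\Omega)\geq\ell_r(v)\geq I(v)$ by concavity.

If $r>r_m$, we use the gap between $I$ and its tangent line. On $[r_m,r]$ the function $V$ is convex and $|H'|\geq2m-1$. Also $V'(r_m)\geq2mV(r_m)\geq2mv$. By Taylor's formula,
\[
\ell_r(v)-I(v)\geq\int_{r_m}^r\big(V(\varrho)-V(r_m)\big)|H'(\varrho)|\,d\varrho\geq m(2m-1)v(r-r_m)^2 .
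\]
On the other hand, $L+1=2m/(1+x+\dots+x^{m-1})$ has derivative at most $9m$ in absolute value, and $L=m$ at $x=x_m$. So $\varepsilon\leq9(r-r_m)$. In this case $\Pi\geq m/2$ and $m>\frac1{4\delta}$. Therefore, for small $\delta$,
\[
\Pi\big(\ell_r(v)-I(v)\big)\geq cm^3\varepsilon^2v>C\varepsilon^2v,
\]
and (\ref{m3}) gives $P(\Omega)>I(v)$. This proves (\ref{iso}).

Suppose that a set attains equality. Then it is a minimizer, and the argument above shows that $\sigma=1$, $\varepsilon=0$ and $V(r)=v$, and that the integrals in (\ref{m3}) vanish. Hence $t=\tau$ on $\Sigma$ and $t=z$ in $\Omega'$, so $B=\beta(t)$ in all of $\Omega$. Since $Q=0$,
\begin{equation}\label{m4}
\nabla^2u=\sqrt{1-t^2}\,g-\frac{JX\otimes JX}{\sqrt{1-t^2}}\qquad\text{on }\Omega\cap\{t<\tau\}.
\end{equation}
Let $o$ be a minimum point of $u$. It lies in $\Omega$, because $t=\tau$ on $\Sigma$ and $D_e(0)<0$. Along a unit speed geodesic $\alpha(\varrho)$ from $o$, (\ref{m4}) is an ordinary differential equation for $X$ with zero initial value. Its solution is $X=\sin\varrho\,\dot\alpha$. For $\varrho<r$ we thus have $t<\tau$, so $\alpha$ does not reach $\Sigma$, and $X$ determines both $\varrho$ and $\dot\alpha$.

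It follows that $B(o,r)\subset\Omega$ contains no cut point of $o$, and that $u=u(o)+1-\cos\varrho$ on it. The trace of (\ref{m4}) gives $\Delta\varrho=H(\varrho)$. Therefore
\[
v\,\Vol(\CP^m)=\Vol(B(o,r))\leq\Vol(\Omega)=v\,\Vol(M).
\]
By (\ref{zhang}) and its equality case, $M$ is holomorphically isometric to $\CP^m$, and $\Omega=B(o,r)$ up to a null set. The converse is clear.
\end{proof}

\section{Examples and applications}\label{Ex}

We first show that the radius $r_m$ is optimal.

\begin{proof}[Proof of Theorem \ref{sharp}]
We use Calabi's ansatz \cite{C}. Let $0<\xi_0<1$. Let $\Theta$ be smooth on $[\xi_0,1]$, positive in the interior and zero at the ends, with $\Theta'(\xi_0)=1$ and $\Theta'(1)=-1$. Let $\psi$ solve $\psi''=\Theta(\psi')$ with $\xi_0<\psi'<1$. For $\eta>0$, the form $\eta\sqrt{-1}\partial\bar\partial\psi(\log|\zeta|^2)$ on $\mathbb C^m\setminus\{0\}$ extends to a K\"ahler form on the blow-up of $\CP^m$.

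The function $\xi=\psi'(\log|\zeta|^2)$ satisfies $|\nabla\xi|^2=2\Theta(\xi)/\eta$. It pushes $\mu$ forward to $m\xi^{m-1}d\xi/(1-q)$, where $q=\xi_0^m$. The Ricci form has the radial potential $m\log|\zeta|^2-\log(\xi^{m-1}\Theta)$, whose derivative in $\log|\zeta|^2$ is
\[
F(\xi)=m-\xi^{1-m}(\xi^{m-1}\Theta)' .
\]
So $\Ric\geq2(m+1)$ provided that $F-2(m+1)\eta\xi$ is nonnegative and nondecreasing.

Let $\bar\xi=\frac m{m+1}\frac{1-q\xi_0}{1-q}$ be the mean value of $\xi$. For small $\eta$ we prescribe
\[
F=m+2(m+1)\eta(\xi-\bar\xi)+F_\eta,\qquad F(\xi_0)=m-1,\quad F(1)=m+1 .
\]
Here $F_\eta$ is smooth and nondecreasing, satisfies $\int F_\eta\xi^{m-1}d\xi=0$, and is supported so close to the ends that $\int|F_\eta|d\xi\leq\eta^2$. Then $\xi^{m-1}\Theta=\int_{\xi_0}^\xi(m-F(y))y^{m-1}dy$ defines an admissible $\Theta$, and $\Ric\geq2(m+1)$.

Take $\Omega=\{\xi<\xi_1\}$, where $\xi_1^m=v+q(1-v)$. Then $\mu(\Omega)=v$ and
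\begin{align*}
\lim_{\eta\to0}P(\Omega)^2&=\frac{4m^2(m+1)\xi_1^{m-1}}{(1-q)^2}\int_{\xi_0}^{\xi_1}(\bar\xi-y)y^{m-1}dy\\
&=\frac{4m^2\xi_1^{m-1}}{(1-q)^2}\big(v-\xi_1^{m+1}+q^{1+\frac1m}(1-v)\big).
\end{align*}
At $q=0$ the last expression equals $I(v)^2$. With $x=v^{1/m}$, its logarithmic derivative at $q=0$ is
\[
2+\frac{1-v}{mv}\Big(m-1-\frac{(m+1)x}{1-x}\Big)=\frac{\Phi(x)}{mv(1-x)} .
\]
This is negative for $x_m<x<1$. Choosing first $q$ and then $\eta$ small proves the theorem.
\end{proof}

We end with the consequences of Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{app}]
The first two parts follow by the usual symmetrization \cite{BeM}. By Theorem \ref{main}, $P(\{\phi>l\})\geq P(\{\phi^*>l\})$ for every $l>0$. Let $v(l)=\mu(\{\phi>l\})$. The coarea formula and H\"older's inequality give
\[
\int_M|\nabla\phi|^pd\mu\geq\int_0^{\max\phi}\frac{I(v(l))^p}{|v'(l)|^{p-1}}\,dl=\int_{\CP^m}|\nabla\phi^*|^pd\mu .
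\]
This is (1). Since rearrangement preserves the $L^2$ norm, the case $p=2$ gives (2).

For (3), let $v(\varrho)=\mu(B(o,\varrho))$. By the coarea formula and Theorem \ref{main}, $v'\geq I(v)$ almost everywhere, as long as $v\leq V(\bar r_m)$. Since $V'=I(V)$, this says that $V^{-1}\circ v$ has derivative at least $1$. Hence $v(r)\geq V(r)$ for all $r\leq\bar r_m$.
\end{proof}

\end{document}
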